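# Chern classes and the motives of mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** *For a Calabi–Yau complete intersection in a toric variety or in a flag variety $G/P$, we compute the action of the motivic Galois group on the cycles of the mirror which correspond to ambient cohomology, at the maximal degeneracy point. The action is given by a multiplicative sequence in the Chern classes. This lifts Libgober's formula from periods to motives. In particular, the Chern classes are determined by the action of one Frobenius element on the $\ell$-adic homology of the mirror.*

## 0. Introduction

Let $V$ be a Calabi–Yau hypersurface in a toric Fano manifold. Let $c(\rho)$ be obtained from the coefficients of the holomorphic period of its mirror by writing factorials as Gamma functions. Extending an observation of [HKTY], Libgober [L] proved that
$$\int_V Q(V)\,J_{i_1}\cdots J_{i_k}=\int_V c(J_1,J_2,\dots)\,J_{i_1}\cdots J_{i_k}.\tag{0.1}$$
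Here the $J_i$ are the divisor classes corresponding to the $\rho_i$, and $Q$ is the multiplicative sequence of $1/\Gamma(1+x)$.

Later work expresses periods of actual cycles through $\widehat\Gamma_V=Q(V)^{-1}$. Iritani [I1], [I2] did this for nef complete intersections in toric orbifolds; see also [KKP], [AGIS]. For flag varieties, the period of the totally positive cycle is given by Chow's theorem [C2] and the Laplace transform of [I3].

These are identities between complex numbers. The zeta values in them are expected to have a motivic origin [KKP], [KY], [BV], and there are $p$-adic analogues [Sh], [BPS]. A motivic statement does not follow from them formally. The Hodge structure of a motive is not known to determine its Galois representations, even when its graded pieces are Tate. In this note we prove the motivic statement.

Let $X$ have dimension $n$. Let $L_1,\dots,L_c$ be nef line bundles with product $K_X^{-1}$, and let $V$ be the corresponding complete intersection, of dimension $m=n-c$. Its mirror is
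$$Z_t=\{W_{1,t}=\dots=W_{c,t}=1\}\subset Y,\qquad \Omega_t=\frac{\Omega}{dW_{1,t}\wedge\dots\wedge dW_{c,t}},$$
where $Y$ is a smooth affine $n$-fold over $\mathbf Q$ with a volume form $\Omega$. We consider two cases.

**(T)** $X$ is any projective simplicial toric variety, with rays $v_1,\dots,v_p$ and divisors $D_i$. The $L_j=\sum_{i\in E_j}D_i$ come from a partition of the rays, as in [BB]. Fix an ample Cartier divisor $\omega=\sum\omega_iD_i$. Then $Y$ is the dual torus, $\Omega$ is its invariant form, and $W_{j,t}=\sum_{i\in E_j}t^{\omega_i}y^{v_i}$. We put $q=1$.

**(F)** $X=G/P$ with $G$ simple, and $Y=Y_q$ is Rietsch's mirror [R] at a general parameter $q\in{\rm Pic}(X)\otimes\mathbf Q_{>0}$. A partition of the terms of its potential gives $W=\sum W_j$ and determines the $L_j$ (section 2). We put $W_{j,t}=tW_j$ and $\omega=c_1(X)$.

For small $t>0$ the variety $Z_t$ is smooth, and $H_m(Z_t,\mathbf Q)$ underlies the limit motive at $t=0$. The motivic Galois group $\mathcal G$ of $\mathbf Q$ therefore acts on it. Let $g\in\mathcal G(A)$, where $A$ is a field of characteristic zero. For example, each $\sigma\in{\rm Gal}(\overline{\mathbf Q}/\mathbf Q)$ gives such an element with $A=\mathbf Q_\ell$. We attach three things to $g$.

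- The scalar $\chi=\chi(g)$ is its action on $H_1(\mathbf G_m)$.
- The class $K_g\in H^2(X,A)$ is the Kummer cocycle of $q$. It is zero if $q=1$.
- The series $\Gamma_g(x)\in1+x^2A[[x]]$ is a universal series defined in section 1.

Write $\Gamma_g(V)$ for the multiplicative sequence of $\Gamma_g$ applied to $T_X-\sum L_j$. For $a\in H^{2k}$ put $\hat a=(2\pi i)^ka$ and $\psi_ga=\chi^ka$.

**Theorem.** *In cases* (T) *and* (F) *there is a linear map $\iota:H^*(X,\mathbf Q)\to H_m(Z_t,\mathbf Q)$ such that $\iota(a)=0$ implies $a\cdot[V]=0$, such that*
$$\int_{\iota(a)}\Omega_t=\int_V\widehat\Gamma_V\,\hat a\,(qt^\omega)^{-1}+O(t|\log t|^n),\tag{0.2}$$
*and such that for every $g$*
$$g\cdot\iota(a)=\iota\big(e^{-K_g}\,\Gamma_g(V)\,\psi_ga\big).\tag{0.3}$$
*In case* (F), *$\iota(1)$ is the class of the totally positive part of $Z_t$.*

Here $(qt^\omega)^{-1}=\exp(-\log q-\omega\log t)$. Formula (0.2) identifies the cycles as the ones predicted by the Gamma class, and it contains (0.1); see section 3. The main assertion is (0.3), which to my knowledge is new even for the quintic.

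Section 1 constructs $\Gamma_g$. Section 2 proves the theorem and deduces formulas for the Chern classes. Section 3 contains examples, including the complete intersections in $Gr(2,5)$ discussed at the end of [L]. The use of equivariant parameters to separate the fixed points is taken from [I1] and [C2].

## 1. The multiplicative sequence of a Galois element

We use Nori motives over $\mathbf Q$ with rational coefficients [HM]. The group $\mathcal G$ is their Tannaka group for the Betti realization. For a pair of varieties over $\mathbf Q(t)$, the nearby motive [Ay] makes the homology of the fibre at small $t>0$ into a motive. We need the following standard properties.

1. Push-forwards, boundary maps, cross products, Thom isomorphisms and transfers for finite étale covers are morphisms of motives.
2. Suppose the pair extends to a smooth family with a smooth relative divisor near $t=0$. Then deformation of compact cycles out of the fibre $t=0$ is a morphism of motives.
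3. The segment from $1$ to $t$ in $H_1(\mathbf G_m,\{1,t\})$ is $\mathcal G$-invariant.

The $\ell$-adic realization is étale homology over the field of Puiseux series, with $\sigma$ acting on the coefficients. A reader interested only in $\sigma$ can read all proofs in that setting. For $b\in\mathbf Q_{>0}$, the element $g$ adds a multiple of the unit circle to the segment from $1$ to $b$. This multiple is the Kummer cocycle of $b$.

Let $\mathfrak X$ be a finite dimensional $\mathbf Q$-vector space on which $g$ acts by $\chi$. Let $\Lambda$ be its completed symmetric algebra, with maximal ideal $I$. An element $\gamma\in\mathcal O(U)^\times\otimes\mathfrak X$ on a variety $U$ defines multivalued functions $\gamma^h$, for $h\in{\rm Hom}(\mathfrak X,\mathbf C)$. Their branches span a rank one local system ${\rm Log}$ of $\Lambda$-modules, with $a\in\mathfrak X$ acting on periods as $2\pi i\,a(h)$.

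Homology with coefficients in ${\rm Log}/I^k$ is a motive by Beilinson's construction [DG, §3]. So $g$ acts semilinearly on homology with coefficients in ${\rm Log}$. The local system is defined over the ring of Laurent polynomials in the $e^a$, for $a$ in a sufficiently fine lattice, and can thus be specialized at any $h$. In formulas for periods we write $a$ for $a(h)$.

Take $\gamma=\prod x_k^{a_k}$ on $\mathbf G_m^N$, and let $\Pi_N=\{\sum x_k=1\}$. The module
$$F_N=H_N(\mathbf G_m^N,\Pi_N;{\rm Log})$$
is the rapid decay homology of $\sum x_k$. By the Künneth formula it is freely generated by a product $\mathfrak h$ of Hankel contours, on which $-2\pi\le\arg x_k\le0$. Put $\Delta_N=\mathfrak h/\prod(1-e^{-a_k})$. Then
$$\int_{\Delta_N}e^{-\sum x_k}\prod x_k^{a_k+l_k}\frac{dx_k}{x_k}=\prod\Gamma(a_k+l_k),\qquad l\in\mathbf Z^N.\tag{1.1}$$

**Lemma 1.** *There is a unique series $\Gamma_g(x)=\exp\sum_{k\ge2}\kappa_k(g)x^k$ such that for all $N$*
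$$g\Delta_N=\frac{\Gamma_g(a_1)\cdots\Gamma_g(a_N)}{\Gamma_g(a_1+\dots+a_N)}\,\Delta_N.\tag{1.2}$$
*It satisfies*
$$\Gamma_g(x)\Gamma_g(-x)=\frac{\chi\sinh(x/2)}{\sinh(\chi x/2)}.\tag{1.3}$$

For $g=\sigma$ this is a form of the theory of Ihara [Ih] and Anderson [A]. We include a proof to fix the normalization.

**Proof.** Take the $a_k$ independent and write $g\Delta_N=B_N\Delta_N$. The series $B_N$ is symmetric. Its constant term is $1$, because modulo $I$ the cycle $\mathfrak h$ is the compact torus. Also $B_1=1$, since $\partial\Delta_1$ is the point $1$.

Consider the map
$$\Pi_2\times\mathbf G_m^{N-1}\to\mathbf G_m^N,\qquad(y_1,y_2;x_0,x_3,\dots)\mapsto(y_1x_0,y_2x_0,x_3,\dots).$$
By (1.1) and Euler's beta integral, it sends $\partial\Delta_2\times\Delta_{N-1}$ to $\pm\Delta_N$. Hence
$$B_N=B_2(a_1,a_2)\,B_{N-1}(a_1+a_2,a_3,\dots).$$
So $\log B_2$ is a symmetric 2-cocycle of the formal additive group. In characteristic zero it is the coboundary of a unique series without constant and linear terms. This gives (1.2).

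Now take $(a_1,a_2)=(x,-x)$. The function $-x_1/x_2$ identifies $\Pi_2$ with $\mathbf G_m\setminus\{1\}$, and ${\rm Log}$ extends over $1$. A small loop $o$ around $1$ therefore satisfies $go=\chi o$. The form $\gamma^h\,dx_1/x_1$ has period $\pm2\pi i$ over $o$ and $\pm\Gamma(x)\Gamma(1-x)$ over $\partial\Delta_2$. As the homology has rank one, $\partial\Delta_2=\pm o/(2\sinh(x/2))$. This gives (1.3). ∎

By (1.3), for even $k$ we have $\kappa_k=(1-\chi^k)b_k/(2k\cdot k!)$, where $b_k$ is the Bernoulli number. For a bundle with $c_1=0$ the multiplicative sequence therefore begins
$$1+\frac{\chi^2-1}{24}c_2+3\kappa_3c_3+\frac{(\chi^2-1)^2}{1152}c_2^2+\frac{\chi^4-1}{2880}(c_2^2-2c_4)+\cdots.\tag{1.4}$$

**Lemma 2.** *If $\kappa_2(g),\dots,\kappa_m(g)$ are nonzero, then $c_2(V),\dots,c_m(V)$ are polynomials in the homogeneous components of $e^{-K_g}\Gamma_g(V)$, with coefficients depending only on $g$. For odd $\ell$ this condition holds on a nonempty open subset of ${\rm Gal}(\overline{\mathbf Q}/\mathbf Q)$.*

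**Proof.** For $k\ge2$, the component of degree $k$ of the logarithm of this class is $k!\,\kappa_k\,{\rm ch}_k(V)$. This proves the first claim.

Let $k\ge3$ be odd. On ${\rm Gal}(\overline{\mathbf Q}/\mathbf Q(\mu_{\ell^\infty}))$, the function $\kappa_k$ is a nonzero multiple of Soulé's character [IKY], [A]. That character is a nonzero homomorphism to $\mathbf Z_\ell$ [So]. Choose $\sigma_1$ in this subgroup with $\kappa_k(\sigma_1)\ne0$ for all odd $k$ with $3\le k\le m$. Choose $\sigma_0$ with $\chi(\sigma_0)$ of infinite order. Since $\kappa_k(\sigma_1^e\sigma_0)=e\kappa_k(\sigma_1)+\kappa_k(\sigma_0)$, the condition holds at $\sigma_1^e\sigma_0$ for large $e$. It is open because the $\kappa_k$ are continuous. ∎

## 2. Cycles on the mirrors of complete intersections

### Reduction to the fixed points

We use the Cayley trick. Put $N=n+c$ and
$$\mathcal Y=Y\times\mathbf A^c\ \supset\ \mathcal Y^\circ=Y\times\mathbf G_m^c,\qquad f=\sum r_j(W_{j,t}-1).$$
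A cycle relative to $f^{-1}(1)$ is extended to infinity by rescaling $r$ on its boundary. Its *periods* are the integrals of $e^{-f}$ times regular $N$-forms.

The hypersurface $f^{-1}(1)\subset\mathcal Y$ is an affine bundle over $Y\setminus Z_t$. So there is an isomorphism of motives
$$\theta:H_N(\mathcal Y,f^{-1}(1))\simeq H_N(Y,Y\setminus Z_t)\simeq H_m(Z_t)(c).$$
With a suitable sign of $\theta$, for every $\eta\in\Omega^n(Y)$ we have
$$\int_\xi e^{-f}\eta\wedge dr=(2\pi i)^c\int_{\theta\xi}\frac{\eta}{dW_{1,t}\wedge\dots\wedge dW_{c,t}}.\tag{2.1}$$
To see this, represent $\xi$ by a tube over $\theta\xi$ on which $r$ is a positive multiple of $(\overline{W_{j,t}-1})_j$. Then (2.1) is the Bochner–Martinelli formula.

Let $T$ be the product of the usual torus acting on $X$ with a copy of $\mathbf G_m^c$. The second factor acts trivially on $X$, and on $L_j$ with weight $\nu_j$. Let $\mathfrak X$ be the space of rational characters of $T$. From now on all classes on $X$ are equivariant.

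The variety $Y$ comes with a map to the dual of the first factor of $T$; in case (T) it is the identity. Let $\gamma$ be its product with $\prod r_j^{-\nu_j}$, and put
$$M=H_N(\mathcal Y^\circ,f^{-1}(1);{\rm Log}).$$
Periods of elements of $M$ contain the additional factor $\gamma^h$.

Both members of this pair are affine. Its homology is thus computed by a finite free complex $C_\bullet$ in degrees $\le N$. In particular $M=\ker(C_N\to C_{N-1})$ is torsion free.

By [HR], for each $h$ the pairing between rapid decay homology and twisted algebraic de Rham cohomology is perfect. Hence a twisted $N$-cycle whose periods all vanish is zero.

**Lemma 3.** *An element of $M\otimes{\rm Frac}\,\Lambda$ which is meromorphic at $h=0$ and has holomorphic periods there lies in $M$.*

**Proof.** Write it in lowest terms as $\xi/\varphi$, where $\varphi$ is a holomorphic germ and $\xi\in C_N$ has holomorphic coordinates. Suppose that $\varphi(0)=0$. At a general point of $\{\varphi=0\}$ the chain $\xi$ is a nonzero cycle. It gives a nonzero homology class because $C_{N+1}=0$. But all its periods vanish there, a contradiction.

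So the coordinates of our element lie in ${\rm Frac}\,\Lambda\cap\mathbf C[[h]]=\Lambda$. ∎

For a fixed point $w\in X$, let $\alpha_1,\dots,\alpha_n$ be the tangent weights and let $\lambda_j=L_j|_w$. Put
$$(a_1,\dots,a_N)=(\alpha_1,\dots,\alpha_n,-\lambda_1,\dots,-\lambda_c),\qquad S_w=\prod_j2\sinh(\lambda_j/2).$$
In both cases we shall find rational functions $x_1,\dots,x_N$ on $\mathcal Y^\circ$, homogeneous of degree one in $r$, with $x_{n+j}=-r_j$ and
$$f=x_1+\dots+x_N+O(t),\qquad\gamma=(qt^\omega)^{-1}|_w\prod x_k^{a_k}.\tag{2.2}$$
The second identity is taken in $\mathcal O^\times\otimes\mathfrak X$, where signs disappear.

**Proposition.** *There are classes $\varepsilon_w\in M\otimes{\rm Frac}\,\Lambda$, meromorphic at $h=0$, with the following properties.*

(i) *We have $g\varepsilon_w=\chi^c\,\Theta_g|_w\,\varepsilon_w$, where $\Theta_g=e^{-K_g}\Gamma_g(V)/\Gamma_g(-\sum\nu_j)$.*

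(ii) *For $a\in H_T^*(X,\mathbf Q)$, the periods of $\varepsilon(a)=\sum_wa|_w\,\varepsilon_w$ are holomorphic at $h=0$.*

(iii) *At $h=0$, the period of $\Omega\wedge dr$ over $\varepsilon(a)$ is $(2\pi i)^c$ times the right side of (0.2). If the periods at $h=0$ of all forms regular on $\mathcal Y$ vanish, then $a\cdot[V]=0$ in $H^*(X)$.*

This implies the theorem, apart from its last sentence. By (ii) and Lemma 3, $\varepsilon$ takes values in $M$. Extend it to the completion of $H_T^*(X)$. By (i),
$$g\varepsilon(a)=\chi^c\varepsilon(\Theta_g\psi_ga).$$
Reduce modulo $I$, push forward to $\mathcal Y$ and apply $\theta$. This defines $\iota$ on $H^*(X,\mathbf Q)$. The factor $\Gamma_g(-\sum\nu_j)$ becomes $1$, and $\chi^c$ is absorbed by the Tate twist in $\theta$. This gives (0.3). The other two assertions follow from (iii) and (2.1).

In both cases $\varepsilon_w$ will be obtained by deforming a rational multiple of $S_w\Delta_N$ out of the fibre $t=0$ of (2.2). Property (i) then results from the following computation. By Lemma 1,
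$$g(S_w\Delta_N)=\frac{\prod\Gamma_g(\alpha_k)}{\Gamma_g(-\sum\nu_j)}\prod_j\frac{\Gamma_g(-\lambda_j)\sinh(\chi\lambda_j/2)}{\sinh(\lambda_j/2)}\;S_w\Delta_N,\tag{2.3}$$
and the $j$-th factor of the last product equals $\chi/\Gamma_g(\lambda_j)$. The constant $q^{-1}|_w$ in $\gamma$ contributes $e^{-K_g}|_w$. The power of $t$ contributes nothing, by property 3 of section 1.

### Toric varieties

Put $z_i=r_jt^{\omega_i}y^{v_i}$ for $i\in E_j$, and $z_{p+j}=-r_j$. Then $f=\sum z_i$. Since $\omega$ is ample and the $L_j$ are nef, the exponents of $t$ induce a triangulation of the Newton polytope of $f$. Its simplices correspond to the maximal cones $w$ of the fan. So $f$ is nondegenerate for small $t$ [GKZ, Ch. 10], and $Z_t$ is smooth.

Take for $x_1,\dots,x_n$ the $z_i$ with $v_i\in w$. Translate $y$ by the power of $t$ which makes them independent of $t$. By ampleness, the remaining $z_i$ with $i\le p$ become divisible by $t$. Thus (2.2) holds, and $x$ is an étale cover of $\mathbf G_m^N$ whose degree $n_w$ is the multiplicity of the cone.

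Let $\varepsilon_w$ be the deformation of the preimage of $S_w\Delta_N/n_w$. Then (i) holds by (2.3).

Let $\mathbf L\subset\mathbf Z^{p+c}$ be the lattice of those $d$ for which $z^d$ does not depend on $(y,r)$. For such $d$ we have $z^d=\pm t^{\omega\cdot d}$. Orient the $\varepsilon_w$ suitably. We claim that for $e\in\mathbf Z^{p+c}$, the period of $(-1)^cz^e\,\Omega\wedge d\log r$ over $\varepsilon(a)$ is
$$\sum_{d\in\mathbf L}z^d\int_X\hat a\,t^{-\omega}\prod_{i\le p}D_i\Gamma(D_i+e_i-d_i)\prod_j2i\sin(\pi L_j)\,\Gamma(e_{p+j}-d_{p+j}-L_j).\tag{2.4}$$

To compute the period over $\varepsilon_w$, expand $e^{-z_i}=\sum_{l_i}(-z_i)^{l_i}/l_i!$ for the rays $v_i\notin w$. This is the convergent expansion of the period in $t$. The term indexed by $l$ integrates to zero unless it is a monomial in $x$. That happens exactly when some $d\in\mathbf L$ has $d_i=e_i+l_i$ for all $v_i\notin w$. The term is then evaluated by (1.1). Since $(-1)^l/l!$ is the value of $D\,\Gamma(D-l)$ at $D=0$, the result is the contribution of $w$ to the localization formula for (2.4). This proves the claim. Monomials not proportional to any $z^e$ have period zero by the same computation.

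Each term of (2.4) is holomorphic near $h=0$. The series converges locally uniformly off finitely many hyperplanes, hence everywhere near $0$ by the maximum principle. This proves (ii).

Now take $e_{p+j}=1$ and $e_i\ge0$. The corresponding forms are regular on $\mathcal Y$, and all nonzero terms with $d\ne0$ have $\omega\cdot d>0$. At $h=0$ the term $d=0$ equals
$$(2\pi i)^c\int_V\widehat\Gamma_V\,\hat a\,t^{-\omega}\prod_iD_i(D_i+1)\cdots(D_i+e_i-1).$$
These products span $H^*(X)$, so (iii) follows.

### Flag varieties

We recall the description of the mirror in [C2, §4]. In the adjoint Langlands dual group, $Y_q$ consists of the elements of the lower Borel subgroup of the form $u_1q\dot w_Pu_2$. Here $q$ lies in the centre of the Levi subgroup, $u_1$ lies in the unipotent radical of the parabolic, and $u_2$ is upper unipotent. The terms of $W$ are the simple root coordinates of $u_1$ and $u_2$. The map $\gamma$ is the projection to the maximal torus.

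Consider the pairs $(t_1,t_2)$ in the maximal torus for which $t_1w_P(t_2)^{-1}$ is central in the Levi subgroup. They act by $y\mapsto t_1yt_2^{-1}$ and rescale the terms of $W$ independently. Hence for $s\in\mathbf G_m^c$ there is an isomorphism
$$\Big(Y_q,\sum s_jW_j\Big)\simeq(Y_{qs^L},W),$$
algebraic in $s$, which preserves $\Omega$ and multiplies $\gamma$ by a monomial in $s$. This defines the $L_j$ together with their linearizations.

The $L_j$ are nef. Indeed, rescaling a term of $u_1$ rescales one coordinate of $q$. For the terms of $u_2$, the exponents are the coefficients of the positive roots $-w_P^{-1}\beta$, with $\beta$ a simple root outside the Levi subgroup. The homogeneity of $W$ gives $\sum L_j=c_1(X)+\sum\nu_j$. By generic smoothness of $(W_1,\dots,W_c)$, the variety $Z_t$ is smooth for general $q$ and small $t$.

We use three known facts, transported by this isomorphism.

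**(F1)** [C1, Theorem 1.2]. Let $\mathcal H$ be the cokernel of
$$d-\sum s_j\,dW_j\wedge{}+d\log\gamma^h\wedge{}:\ \Omega^{n-1}(Y)[s^{\pm1},h]\to\Omega^n(Y)[s^{\pm1},h].$$
There is an isomorphism $\Phi:\mathcal H\to H_T^*(X)[s^{\pm1}]$ with $\Phi(\Omega)=1$. It carries the Gauss–Manin connection to $s_j\partial_j-L_j\star$, where $\star$ is the quantum product at $qs^L$.

**(F2)** [BK], [C2, §4]. The variety $Y_q$ has a torus chart in which
$$\Omega=\pm\prod\frac{dx_k}{x_k},\qquad W=\sum x_k+\sum q_iP_i(x),\qquad\gamma=q^{-1}|_w\prod x_k^{\alpha_k}.$$
Here $w$ is the base point of $G/P$ and the $P_i$ are Laurent polynomials. The Weyl group acts birationally on $Y_q$. It preserves $W$ and $\pm\Omega$, commutes with the grading, and makes $\gamma$ equivariant.

**(F3)** [C2]. On the totally positive part $Y_+$, the $W_j$ are positive and $W$ is proper. At $h=0$, for $s_j>0$,
$$\int_{Y_+}e^{-\sum s_jW_j}\eta=\int_X\widehat\Gamma_X\,q^{-1}s^{-L}\,\mathbf J(s)\Phi(\eta).$$
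Here $\mathbf J$ is the matrix power series with $\mathbf J(0)=1$ and $s_j\partial_j(s^{-L}\mathbf J)=-s^{-L}\mathbf J\circ(L_j\star)$.

Put $s=tr$ and compose the chart in (F2) with the Weyl group action. This gives birational coordinates satisfying (2.2) for every fixed point.

The operators $L_j\star$ are polynomial in $s$, because the $L_j$ are nef. Along a ray in $s$, conjugation by the grading makes them $O(|s|)$. Gronwall's inequality gives $\|\mathbf J(s)\|\le Ce^{C|s|}$, uniformly for $h$ near $0$.

Let $\mathcal C$ be the Hankel contour around the negative real axis. For small $t$, for $b\in H_T^*(X)$ and for $\eta\in\Omega^n(Y)[r^{\pm1}]$, define
$$\mathcal P_b(\eta)=\int_{\mathcal C^c}e^{\sum r_j}\left(\int_X\widehat\Gamma_X\,b\,(qt^\omega)^{-1}r^{-L}\,\mathbf J(tr)\Phi(\eta)\right)dr.\tag{2.5}$$
This is holomorphic near $h=0$. It can be integrated termwise, using $\int_{\mathcal C}e^rr^{-\lambda}dr=2\pi i/\Gamma(\lambda)$.

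By (F1) and integration by parts, $\mathcal P_b$ vanishes on twisted exact forms of $\mathcal Y^\circ$ and is flat in $t$. We call a functional with these two properties a *solution*. The periods of any cycle form a solution.

Localization gives $\mathcal P_b=\sum_wb|_w\mathcal P_w$. Each $\mathcal P_w(\eta)$ is $t^{-\omega|_w}$ times a Laurent series in $t$, and
$$\mathcal P_w(\Omega)=(2\pi i)^c\,(qt^\omega)^{-1}|_w\,\frac{\prod\Gamma(\alpha_k)}{\prod\Gamma(\lambda_j)}\,(1+O(t)).\tag{2.6}$$

**Lemma 4.** *For general $h$, the $\mathcal P_w$ form a basis of the space of solutions.*

**Proof.** They are independent, because the weights $\omega|_w$ are distinct. It remains to bound the dimension over $\mathbf C(t)$ of the top de Rham cohomology by $\dim H^*(X)$. By (F1) this cohomology is the quotient of $H_T^*(X)[s^{\pm1}]$, specialized at $h$, by the relations
$$(k_j-L_j\star{}+t^{-1}s_j)\,s^k\phi=0,\qquad k\in\mathbf Z^c.$$

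By the divisor axiom, $k_j-L_j\star$ is congruent modulo $s_j$ to cup product with $k_j-L_j$. This is invertible for general $h$. So each exponent $k_j$ can be raised without lowering the others, and the elements with $k\ge0$ span the quotient.

Let $\phi$ run through a homogeneous basis, and give $s^k\phi$ the weight $\sum k_j+\deg_{\mathbf C}\phi$. If $k\ge0$ and $k_j>0$, then
$$t^{-1}s^k\phi=(L_j\star{}-k_j+1)\,s^ks_j^{-1}\phi.$$
The right side has no greater weight than the left, and its coefficients do not involve $t$. Fix a bound on the weight, and work modulo the span of the elements with $k=0$. We obtain a finite linear system with matrix $t^{-1}-B$, where $B$ is constant. This matrix is invertible over $\mathbf C(t)$. So the elements with $k=0$ span. ∎

Fix $w$. The birational coordinates give an open immersion into $\mathcal Y^\circ$ of a set $\{u(x,t)\ne0\}\subset\mathbf G_m^N$, for $t\ne0$. Here $u$ is a polynomial over $\mathbf Q$, homogeneous in $x$, and $u(x,0)\not\equiv0$. Let $U=\{u(x,0)\ne0\}$.

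There are two maps defined on $H_N(U,U\cap\Pi_N;{\rm Log})$. The first is the deformation ${\rm sp}$, with values in $M$. The second is the push-forward to $F_N$, which we write as $\xi\mapsto\mu(\xi)\Delta_N$. The second map commutes with $g$, and the first does so up to the factor $e^{-K_g}|_w$.

**Lemma 5.** *The map $\mu$ is not zero.*

**Proof.** The weights $\alpha_k$ lie in an open half-space, and the $\nu_j$ are independent parameters. So the conditions $a_k(h)>0$ and $\sum a_k(h)<1$ define a nonempty open set of real $h$. Take a rational $h$ in it.

The residue on $\Pi_N$ of $\prod x_k^{a_k-1}dx_k/(1-\sum x_k)$ lifts to a nonzero holomorphic form of top degree on a smooth projective Fermat hypersurface. By Hodge theory, such a form has nonzero class on every dense Zariski open subset. Hence some twisted cycle in $U\cap\Pi_N$ has nonzero image in the homology of $\Pi_N$.

The set $U$ is stable under scaling, and the monodromy along the orbits is $e^{2\pi i\sum a_k}\ne1$. So the twisted homology of $U$ vanishes, and our cycle bounds a relative cycle.

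Thus the push-forward is nonzero at a Zariski dense set of characters. By generic base change, $\mu\ne0$. ∎

The periods of ${\rm sp}(\xi)$ are $t^{-\omega|_w}$ times Laurent series in $t$. By Lemma 4 they form a multiple of $\mathcal P_w$. By (2.2) and (1.1), the period of $\Omega\wedge dr$ has leading term
$$\pm\mu(\xi)\,(qt^\omega)^{-1}|_w\prod\Gamma(\alpha_k)\prod\Gamma(1-\lambda_j).$$
Compare this with (2.6) using Euler's reflection formula. We find that ${\rm sp}(\xi)$ has periods $\pm\mu(\xi)S_w^{-1}\mathcal P_w$.

By Lemma 5, there is therefore a class $\varepsilon_w$, meromorphic in $h$, with periods $\mathcal P_w$. Since periods determine cycles,
$${\rm sp}(\xi)=\pm\mu(\xi)\,S_w^{-1}\varepsilon_w\quad\text{for all }\xi.$$
Applying $g$ to this identity and using (2.3) gives (i).

The periods of $\varepsilon(a)$ are given by $\mathcal P_{\hat a}$, so (ii) holds. For (iii), put $h=0$ and take $\eta$ with $\Phi(\eta)=r^k\phi$, where $\phi\in H^*(X)$. The leading term of (2.5) is
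$$(2\pi i)^c\int_X\widehat\Gamma_X\,\hat a\,\phi\,(qt^\omega)^{-1}\prod_j\frac1{\Gamma(L_j-k_j)}.$$
The case $\eta=\Omega$ gives the first part of (iii). For large $k$ the form $\eta\wedge dr$ can be chosen regular on $\mathcal Y$, and $1/\Gamma(L_j-k_j)$ is $L_j$ times a unit. Since $\phi$ is arbitrary, the second part follows. This proves the proposition.

It remains to identify $\iota(1)$. We invert the Laplace transform as in [I2], [I3]. Let $\eta\in\Omega^n(Y)$, and let $F(s)$ be the integral in (F3). Let $\rho(v)\,dv$ be the push-forward of $\eta|_{Y_+}$ under $(W_1,\dots,W_c)$. For ${\rm Re}\,v_j<0$,
$$\int_{[1,\infty)^c}e^{s\cdot v}F(s)\,ds=\int\rho(v')\prod_j\frac{e^{v_j-v_j'}}{v_j'-v_j}\,dv'.$$
The right side is holomorphic on $(\mathbf C\setminus[0,\infty))^c$. Its iterated jump across the cuts is $(2\pi i)^c\rho$.

When all $|v_j|$ are large, the exponential bound on $\mathbf J$ lets us continue the left side by rotating the rays of integration through angles $\pm\pi$. Its iterated jump is $\int_{\mathcal C^c}e^{s\cdot v}F(s)\,ds$.

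Set $v_j=1/t$ and use (2.1) and (2.5). It follows that $Y_+\cap Z_t$ and $\iota(1)$ have the same periods for all regular $m$-forms. As $Z_t$ is smooth and affine, their classes are equal. The theorem is proved. ∎

**Corollary.** *The ambient cohomology $H^*_{\rm amb}(V)=H^*(X,\mathbf Q)/{\rm Ann}[V]$ is a subquotient of the limit motive of the mirror, and*
$$g\cdot1=e^{-K_g}\Gamma_g(V).$$

1. *This motive lies in the Tannakian category generated by $\mathbf Q(1)$, the Kummer motives of $q$, and the motives $F_2/I^k$. In particular it is mixed Tate. Its $\ell$-adic realization is unramified outside $\ell$ and the primes occurring in $q$.*
2. *For odd $\ell$, infinitely many primes have a Frobenius element $\sigma$ such that the single class $\sigma\cdot1$ determines all Chern classes of $V$ in $H^*_{\rm amb}(V)$.*
3. *If $\dim V=3$, then*
$$g\cdot1=e^{-K_g}\Big(1+\frac{\chi^2-1}{24}\,c_2(V)+3\kappa_3(g)\,c_3(V)\Big).\tag{2.7}$$
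*If $\dim V=4$, the bracket is replaced by (1.4).*

**Proof.** The graded ideal ${\rm Ann}[V]$ contains $\ker\iota$, and it is stable under the operators in (0.3). Those operators depend only on $\chi$, $K_g$ and the action of $g$ on $F_2$. The $\ell$-adic realization of $F_2$ comes from the Fermat curves of $\ell$-power degree, which have good reduction outside $\ell$. This proves 1. Assertion 2 follows from Lemma 2 and Chebotarev's theorem, and assertion 3 from (1.4). ∎

## 3. Concluding remarks

**1. Libgober's series.** In case (T), let $a$ be the multiplicative class of $V$ defined by the series $\sinh(x/2)/(x/2)$. Then $\widehat\Gamma_V\hat a=\sum_k(-1)^kQ_k(V)$. Apply the reflection formula to (2.4). It gives
$$\int_{\iota(a)}\Omega_t=\sum_dt^{\omega\cdot d}\int_Vt^{-\omega}\,\frac{\prod_j\Gamma(1+L_j\cdot d-L_j)}{\prod_i\Gamma(1+D_i\cdot d-D_i)}.$$
For a hypersurface, the last fraction is $c(d-J)$. As $\omega$ varies, the leading terms of this identity and of (0.2) give (0.1). So Libgober's series is the period of a rational cycle, and (0.3) gives all Galois conjugates of that cycle.

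**2. Examples.** The potential of $Gr(2,5)$ has five terms, each corresponding to the hyperplane class $H$. The partitions $1+1+3$ and $1+2+2$ give mirrors of the threefolds $X_{1,1,3}$ and $X_{1,2,2}$ of [BCKS]. Their periods are not hypergeometric, and [L] obtains only the ratio of their two $\Gamma$-sequences. Formula (2.7) applies to each of them, just as it does to the quintic:

| $V$ | $\int_V c_2H$ | $\int_V c_3$ |
|---|---|---|
| quintic | 50 | −200 |
| $X_{1,1,3}$ | 66 | −150 |
| $X_{1,2,2}$ | 68 | −120 |

Suppose that $\sigma$ fixes the $\ell$-power roots of $1$ and of $q$. Then $\sigma\cdot1-1$ is the class of a point multiplied by $-600\,\kappa_3(\sigma)$, $-450\,\kappa_3(\sigma)$ and $-360\,\kappa_3(\sigma)$ respectively.

**3. Limitations.** One expects (0.3) to hold for every mirror pair defined over $\mathbf Q$. We have not proved this: the argument needs a torus acting on the ambient variety with isolated fixed points. For singular toric varieties we have treated only the ordinary cohomology of $X$, which contains the Chern classes, and not the twisted sectors.
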